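\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\e}{\varepsilon}
\newcommand{\W}{\mathcal{W}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\hd}{\mathcal{H}^{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\mres}{\mathbin{\vrule height 1.6ex depth 0pt width 0.13ex\vrule height 0.13ex depth 0pt width 1.3ex}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
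\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Spherical Shells and the Least Wasserstein Distance]{Spherical Shells Minimize the Perimeter-Regularized Wasserstein Distance Between Disjoint Shapes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the global minimizers of
\[
\inf\Big\{P(E)+\lambda W_p(\mathcal L^n\mres E,\mathcal L^n\mres F)\colon |E\cap F|=0,\ |E|=|F|=1\Big\}
\]
for all large $\lambda$. In every dimension $n\geq2$ and for every $p\in[1,\infty)$, the minimizing pair is unique up to translation, and $E$ is the region between two concentric spheres. Along the way we prove the compactness and lower bound conjectured by Lussardi, Peletier and R\"oger for the zero-thickness limit of this energy. We also show that radial symmetry can fail at intermediate values of $\lambda$.
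\end{abstract}

\maketitle

\section{Introduction}

A shape can be moved off itself cheaply only if it is thin, whereas surface tension asks it to be round. In this paper we identify the outcome of this competition when transport is expensive. For $n\geq 2$, $p\in[1,\infty)$ and $\lambda>0$, the problem is
\begin{equation}\label{problem}
\inf\Big\{P(E)+\lambda W_p(E,F)\colon E,F\subset\RR^n,\ |E\cap F|=0,\ |E|=|F|=1\Big\},
\end{equation}
where $P$ is the perimeter and $W_p(E,F)$ is the $p$-Wasserstein distance between $\mathcal L^n\mres E$ and $\mathcal L^n\mres F$. We write $\W_p(E)$ for the infimum of $W_p(E,F)$ over the sets $F$ that are disjoint from $E$ and have the same volume.

Buttazzo, Carlier and Laborde \cite{BCL} proved that \eqref{problem} has a solution when $n=2$, and Xia and Zhou \cite{XZ} treated higher dimensions for small $\lambda$ and a restricted range of $p$. Existence for all $n$, $p$ and $\lambda$ is the main theorem of Novack, Topaloglu and Venkatraman \cite{NTV}. It was obtained independently by Candau-Tilh and Goldman \cite{CG}, who also showed that the minimizers are balls when $\lambda$ is small. Balls are the \emph{maximizers} of $\W_p$ at given volume \cite{BCT,CGM}; see also the thesis \cite{CT}. The description of the minimizers was left open in \cite{NTV}, and to our knowledge none has been identified for $n\geq2$ outside the small $\lambda$ regime. We upgrade existence to uniqueness and an exact description for all large $\lambda$. Throughout,
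\[
d:=n-1,\qquad s_d:=\hd(\Sph^d),\qquad \gamma:=\frac{d}{12}+\frac{(p+3)d^2}{24},
\]
and a \emph{shell} is the region between two concentric spheres.

\begin{theorem}[Shape and uniqueness]\label{main}
For every $n\geq2$ and $p\in[1,\infty)$ there is $\lambda_0$ such that, for $\lambda\geq\lambda_0$, problem \eqref{problem} has exactly one minimizing pair $(E,F)$, up to translations and null sets. The set $E$ is a shell, and $F$ is the union of two concentric shells adjacent to it. As $\lambda\to\infty$, the thickness of $E$ is $(2+o(1))\lambda^{-1/2}$ and the minimum equals
\[
2\sqrt\lambda+\big(\gamma(2s_d)^{2/d}+o(1)\big)\lambda^{\frac12-\frac nd}.
\]
\end{theorem}

This follows from an inequality of isoperimetric type in which $\lambda$ does not appear. At fixed volume, the perimeter of a shell increases strictly with its inner radius. Hence, for every set $E$ of finite perimeter and finite positive volume that is not a ball, there is exactly one centered shell $E^*$ with $|E^*|=|E|$ and $P(E^*)=P(E)$.

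\begin{theorem}[Shell inequality]\label{shell theorem}
For every $n\geq2$ and $p\in[1,\infty)$ there is $I_0$ such that, if $0<|E|<\infty$ and $I_0|E|^{d/n}\leq P(E)<\infty$, then
\[
\W_p(E)\geq\W_p(E^*).
\]
Equality holds only if $E$ is a translate of $E^*$ up to a null set.
\end{theorem}

This behavior is very different from that of Gamow's liquid drop model, where strong repulsion leads to fragmentation and nonexistence \cite{KM}. Here strong repulsion produces a single closed membrane. Indeed, for $p=1$ the energy is the model of lipid bilayers introduced by Peletier and R\"oger \cite{PR}, and Theorem \ref{main} says that its ground state at large mass is a round vesicle. In \cite{PR} the zero-thickness limit in the plane was shown to be the elastica functional. For $n=3$, Lussardi, Peletier and R\"oger \cite{LPR} proved a lower estimate at fixed thickness and constructed recovery sequences for smooth surfaces. They stated the matching compactness and lower bound as \cite[Conjecture 2.4]{LPR}. Lussardi and R\"oger \cite{LR} proved such a statement for a related energy of surfaces carrying a director field. The first half of our argument proves the conjecture, and extends it to all $n$ and $p$. Let
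\[
\mathcal D_\e(E):=\frac1{\e^2}\Big(P(E)+\frac{\W_p^p(E)}{p\,\e^{p+1}}-\frac{p+1}{p}\,\frac{|E|}{\e}\Big),\qquad
\mathcal B(A):=\frac{|A|^2}{12}+\frac{p+3}{24}(\tr A)^2 .
\]

\begin{theorem}[Zero-thickness limit]\label{thin theorem}
Let $\e_j\to0$, and suppose that $|E_j|/\e_j$ and $\mathcal D_{\e_j}(E_j)$ are bounded. Then there is an integral $d$-varifold $V$ such that, along a subsequence, $\partial^*E_j\to2V$ as varifolds and $\e_j^{-1}\mathcal L^n\mres E_j\overset{*}{\rightharpoonup}2\|V\|$. Moreover, $V$ is a curvature varifold in the sense of Hutchinson \cite{Hut}, and its second fundamental form $A$ satisfies
\[
2\int\mathcal B(A)\,d\|V\|\leq\liminf_{j\to\infty}\mathcal D_{\e_j}(E_j).
\]
\end{theorem}

For $n=3$ and $p=1$ one has $\mathcal B=\frac14H^2-\frac16K$, which is the integrand in \cite{LPR}.

The proofs use no regularity theory for minimizers. We label each particle by the place and the time at which it first leaves $E$. This turns the energy into an integral over $\partial E\times(0,1)$, and it replaces the decomposition into transport rays of \cite{PR,LPR}, which is special to $p=1$. Curvature enters through the loss of density along McCann's displacement interpolation \cite{McCann}. Theorem \ref{thin theorem} and a sharp Willmore-type inequality then show that almost optimal sets converge to a double sphere. For smooth submanifolds of dimension at least three, that inequality follows from recent work of Case and Mengesha \cite{CM}, who adapt an argument of Frank and Lieb \cite{FL}. In Appendix \ref{app A} we carry this argument over to varifolds. Finally, we calibrate the two halves of the shell exactly, up to a total mean curvature term. We estimate that term by a second order expansion in the spirit of Fuglede \cite{Fug} and Glaudo \cite{Gla}, although our surfaces need not be graphs over the sphere.

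In view of \cite{CG} and Theorem \ref{main}, one might expect a ball or a shell for every $\lambda$. This is false, as we show in Appendix \ref{app B} by making the comparison of discs, strips and rings in \cite[Section 2]{PR} quantitative.

\begin{proposition}[Symmetry breaking]\label{breaking}
If $n=2$, $p=1$ and $\lambda=5\pi$, no minimizer $E$ of \eqref{problem} is radially symmetric.
\end{proposition}

We do not determine the minimizers for intermediate $\lambda$. Our constants $\lambda_0$ and $I_0$ come from a compactness argument and are not explicit.

\section{Notation and Preliminaries}

We fix $\bar p<\infty$ larger than the exponent of interest. Positive constants $c$, $C$, and those implied by $O(\cdot)$, are uniform in $p\in[1,\bar p]$. We set $\CC(E):=\W_p^p(E)/p$, and $w:=\tau(1-\tau)$ for $\tau\in[0,1]$. Matrices carry the Hilbert--Schmidt norm, and $P_\xi:=I-\xi\otimes\xi$ for a unit vector $\xi$.

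A \emph{smooth set} is a bounded open set $E$ with smooth boundary $\Sigma$; its outer normal is $\nu$. For functions on $\Sigma$, the symbols $\nabla$, $D$, $\Div$ denote tangential derivatives, so that $DY\nu=0$. Integrals over $\Sigma$ and over $Z:=\Sigma\times(0,1)$ are taken with respect to $\hd$ and $\hd\otimes d\tau$.

\begin{theorem}[Known properties of $\W_p$]\label{known}
Let $E,\tilde E$ have finite volume.
\begin{enumerate}[(i)]
\item \textup{\cite[Proposition 2.1]{CG}} There is a unique $F$ attaining $\W_p(E)$, and optimal plans from $E$ to $F$ move mass by at most $C|E|^{1/n}$.
\item \textup{\cite[Lemma 2.5, Proposition 2.6]{NTV}} We have $\W_p(rE)=r^{1+n/p}\W_p(E)$ and
$|\W_p^p(E)-\W_p^p(\tilde E)|\leq C\max\{|E|,|\tilde E|\}^{p/n}|E\triangle\tilde E|$.
\end{enumerate}
\end{theorem}

\begin{remark}[Approximation]\label{approx}
By (i) and H\"older's inequality, $\W_p(E)\to\W_1(E)$ as $p\downarrow1$. Let $E$ have finite volume and perimeter, and let $p\geq1$. By (ii) and \cite[Theorem 13.8]{Maggi}, there are smooth sets $E_i$ and exponents $p_i>1$ with $|E_i\triangle E|\to0$, $P(E_i)\to P(E)$, $p_i\to p$ and $\W_{p_i}(E_i)\to\W_p(E)$. We therefore work with smooth sets and $p>1$, and keep all estimates uniform as $p\downarrow1$.
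\end{remark}

The first lemma describes the transport as it is seen from the boundary.

\begin{lemma}[Crossing coordinates]\label{crossing}
Let $E$ be a smooth set, let $p\in(1,\bar p]$, and let $T$ be the optimal map for $\W_p(E)$. There is a Borel set $\mathcal A\subset Z$ carrying a length $\ell>0$, a unit vector $\theta$ with $\theta\cdot\nu\geq0$, and a symmetric matrix $B$, with the following properties.
\begin{enumerate}[(i)]
\item The matrices $I-\tau B$ and $I+(1-\tau)B$ are positive definite and have the same determinant $\rho$.
\item Let $v=\ell\theta$ and $J=\rho\,\theta\cdot\nu$. For Borel $f\geq0$,
\[
\int_Ef(x,T(x)-x)\,dx=\int_{\mathcal A}f(z-\tau v,v)\,J\ell .
\]
\item There are Borel maps $\vartheta\colon Z\to\overline{B(0,1)}$ and $\varphi\colon Z\to[-1,1]$, Lipschitz in $z$ and locally Lipschitz in $\tau$ respectively, with $w|D\vartheta|+w|\partial_\tau\varphi|\leq C$. Almost everywhere on $\mathcal A\cap\{\frac12\leq\ell\leq2\}$,
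\[
\vartheta=\theta,\qquad\varphi=\log\ell,\qquad \ell\,D\vartheta=P_\theta BQP_\nu,\qquad\partial_\tau\varphi=-\theta\cdot B\theta,
\]
where $Q:=P_\theta+\sqrt{p-1}\,\theta\otimes\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c_p(v)=|v|^p/p$. The support $\Gamma$ of the optimal plan is compact, and
\begin{equation}\label{monotone}
c_p(y-x)+c_p(y'-x')\leq c_p(y'-x)+c_p(y-x')\qquad\text{for }(x,y),(x',y')\in\Gamma.
\end{equation}
Write $v=\ell\theta=y-x$ and $z=x+\tau v$, and similarly with primes. We first prove a version of Mather's shortening lemma \cite[Chapter 8]{Vil} that is uniform in $p$. If $\ell,\ell'\in[1/L,L]$ and $\zeta:=z'-z-(\tau'-\tau)v'$, then
\begin{equation}\label{mather}
\mathsf d:=\big(|\theta-\theta'|^2+(p-1)|\ell-\ell'|^2\big)^{1/2}\leq C_L|\zeta|/w .
\end{equation}
Put $u_1=\tau v+(1-\tau)v'$ and $u_2=\tau v'+(1-\tau)v$, so that $y'-x=u_1+\zeta$ and $y-x'=u_2-\zeta$. We have $|u_1|^2=(\tau\ell+(1-\tau)\ell')^2-w\ell\ell'|\theta-\theta'|^2$, and similarly for $u_2$. Hence $c_p(u_1)+c_p(u_2)\leq c_p(v)+c_p(v')-w\mathsf d^2/C_L$, and \eqref{monotone} gives
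\[
w\mathsf d^2/C_L\leq c_p(u_1+\zeta)-c_p(u_1)+c_p(u_2-\zeta)-c_p(u_2).
\]
As $\mathsf d\leq C_L$, we may assume $|\zeta|\leq1/(4L)$. The right side is then at most $C_L|\zeta|$, which settles the case $|\theta-\theta'|\geq1$. Otherwise $|u_i|\geq1/(2L)$, and $|\nabla c_p(u_1)-\nabla c_p(u_2)|\leq C_L\mathsf d$ because $\nabla c_p(u)=|u|^{p-1}u/|u|$. The right side is now at most $C_L(\mathsf d|\zeta|+|\zeta|^2)$, and \eqref{mather} follows.

If $z=z'$, then \eqref{monotone} and the triangle inequality give
\[
\ell^p+\ell'^p\leq(\tau\ell+(1-\tau')\ell')^p+(\tau'\ell'+(1-\tau)\ell)^p.
\]
By strict convexity, $(\tau\ell-\tau'\ell')((1-\tau)\ell-(1-\tau')\ell')\leq0$. For $\tau<\tau'$ this forces $\tau\ell\leq\tau'\ell'$ and $(1-\tau)\ell\geq(1-\tau')\ell'$. Therefore
\begin{equation}\label{time lip}
|\log\ell'-\log\ell|\leq\int_\tau^{\tau'}\frac{ds}{s(1-s)}.
\end{equation}

Let $K$ be the set of $(z,\tau)\in Z$ that arise from pairs in $\Gamma$ with $x\neq y$. By \eqref{mather}, $v$ is a well defined function on $K$, and it is Lipschitz on each of the sets $\{1/L\leq\ell\leq L,\ w\geq1/L\}$. From the relatively closed set $K\cap\{\frac12\leq\ell\leq2\}$ we extend $\theta$ in $z$ for each $\tau$, and $\log\ell$ in the variable $\log\frac\tau{1-\tau}$ for each $z$. McShane's formula, followed by truncation, gives Borel extensions $\vartheta,\varphi$. They satisfy the bounds in (iii) by \eqref{mather} and \eqref{time lip}.

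By \cite{GM}, $T=\mathrm{Id}-\nabla c_p^*(\nabla\phi)$, where $\phi$ is an infimum of functions $c_p(\cdot-y)+\text{const}$ with $y$ in a compact set disjoint from $E$. So $\phi$ is locally semiconcave in $E$. By Alexandrov's theorem, $T$ is differentiable relative to a Borel set $E'\subset E$ of full measure, on which $D^2\phi\leq D^2c_p(v)=\ell^{p-2}Q^2$. Thus
\[
U:=Q\,DT\,Q^{-1}=I-\ell^{2-p}Q^{-1}D^2\phi\,Q^{-1}
\]
is symmetric and nonnegative. Since $T$ preserves volume and is essentially injective, we may assume that $\det U=1$, $T(x)\notin\overline E$ and $(x,T(x))\in\Gamma$ on $E'$.

Send $x\in E'$ to the place and time $(z,\tau)$ at which the segment from $x$ to $T(x)$ first meets $\Sigma$. There $\theta\cdot\nu\geq0$. This Borel map is injective, with inverse $X(z,\tau)=z-\tau v$, and we let $\mathcal A$ be its image. Put $U_\tau=(1-\tau)I+\tau U$ and $B=(U-I)U_\tau^{-1}$. Then $I-\tau B=U_\tau^{-1}$ and $I+(1-\tau)B=UU_\tau^{-1}$, which gives (i). Differentiating $v=T(X)-X$ at almost every point of each piece of $\mathcal A$ on which $v$ is Lipschitz, we find
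\[
dX=Q^{-1}U_\tau^{-1}Q\,(dz-v\,d\tau),\qquad dv=Q^{-1}BQ\,(dz-v\,d\tau).
\]
The Jacobian of $X$ is $\rho\,v\cdot\nu$, so (ii) is the area formula. The identities in (iii) follow from $\ell\,d\theta=P_\theta\,dv$ and $d\ell=\theta\cdot dv$.
\end{proof}

On $\mathcal A$ we define $\kappa$, $\beta$ and $N$ by
\[
B=\kappa\ell\,P_\theta+\beta\,\theta\otimes\theta+N,\qquad\tr N=\theta\cdot N\theta=0 .
\]
When $N=0$, property (i) determines $\rho$ and $\beta$ in terms of $\tau$ and $y=\kappa\ell$. With $\xi_0=(1-\tau y)^{-d}$ and $\xi_1=(1+(1-\tau)y)^{-d}$, their values are
\[
\rho_0(\tau,y):=\big((1-\tau)\xi_0+\tau\xi_1\big)^{-1},\qquad\beta_0(\tau,y):=\rho_0\,(\xi_1-\xi_0).
\]
For small $y$ we have $\beta_0=-dy+O(y^2)$ and $\rho_0=1-wy^2\varrho(\tau,y)$, where $\varrho$ is smooth up to $\tau=0,1$ and $\varrho(\tau,0)=dn/2$.

\begin{lemma}[Loss of density]\label{density}
On $\mathcal A$ we have $w|B|\leq C$ and $1-\rho\geq cw\min\{|B|,|B|^2\}$. Where $|B|$ is small enough,
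\[
1-\rho=\tfrac w2|B|^2\big(1+O(|B|)\big),\qquad\rho\leq\rho_0(\tau,\kappa\ell)-cw|N|^2,\qquad\beta=\beta_0(\tau,\kappa\ell)+O(|N|^2).
\]
\end{lemma}

\begin{proof}
The eigenvalues $b_i$ of $B$ lie in $(-\frac1{1-\tau},\frac1\tau)$, and $-\log\rho=\sum_if(b_i)$ with
\[
f(b)=-(1-\tau)\log(1-\tau b)-\tau\log(1+(1-\tau)b).
\]
This function is convex, $f(0)=f'(0)=0$, and $f''(b)=w(1+O(b))$ near $0$. The first three assertions follow.

For $|s|\leq1$, the symmetric matrix $(I+s(B-N))^{-1/2}N(I+s(B-N))^{-1/2}$ is traceless. Hence $\det(I+s(B-N))=(1+s^2\eta)\det(I+sB)$ with $c|N|^2\leq\eta\leq C|N|^2$. Taking $s=-\tau$ and $s=1-\tau$ gives
\[
1-\tau\beta=\rho\,\xi_0(1+\tau^2\eta_0),\qquad1+(1-\tau)\beta=\rho\,\xi_1(1+(1-\tau)^2\eta_1).
\]
Eliminating $\beta$ yields $\rho^{-1}=\rho_0^{-1}+w(\tau\xi_0\eta_0+(1-\tau)\xi_1\eta_1)$. Subtracting the two equations then gives the formula for $\beta$.
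\end{proof}

We turn to the radial configurations. Orient a sphere so that $D\nu=kP_\nu$, where $k$ is small and of either sign. For $m$ near $1$, define $\ell_*=\ell_*(\tau;k,m)$ by
\[
\int_{-\tau\ell_*}^{(1-\tau)\ell_*}(1+ks)^d\,ds=m .
\]
The map $z-\tau\ell_*\nu\mapsto z+(1-\tau)\ell_*\nu$ preserves volume. It carries a layer of volume $m$ per unit area from one side of the sphere to the other. Differentiating in $\tau$ shows that $(\log\ell_*)'=-\beta_0(\tau,k\ell_*)$, and that the volume element is $\rho_0(\tau,k\ell_*)\ell_*\,d\tau$. The cost per unit area is therefore
\[
\Psi(k,m):=\frac1p\int_0^1\rho_0(\tau,k\ell_*)\,\ell_*^{p+1}\,d\tau .
\]
It is smooth in $(k,m,p)$ and even in $k$, and $\Psi(0,m)=m^{p+1}/p$. Put
\[
g_\mu(\ell):=\mu\ell-\ell^{p+1}/p,\qquad g:=g_{1+1/p},\qquad\text{so that}\quad g(\ell)=1-\tfrac{p+1}2(\ell-1)^2+O(|\ell-1|^3).
\]
If $|m-1|\leq k^2$, then $\ell_*=1-\frac{dk}2w'+O(k^2)$. In particular,
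\begin{equation}\label{Psi}
\Psi(k,1)-\frac1p=\int_0^1\big(1-\rho_0\,g(\ell_*)\big)\,d\tau=\gamma k^2+O(k^4).
\end{equation}

\begin{lemma}[Calibration of a layer]\label{layer}
There is $\delta>0$ with the following property. Let $|k|\leq\delta$, $|m-1|\leq k^2$ and $\mu=\partial_m\Psi(k,m)$. Then there are smooth functions $a(\tau)$, $b(\tau)$ with
\[
|a|\leq Cw|k|,\qquad|a'|\leq C|k|,\qquad b=12\gamma wk\,(1+O(k)),
\]
such that
\[
L(\tau,\ell,\kappa):=-\rho_0(\tau,\kappa\ell)g_\mu(\ell)-a\beta_0(\tau,\kappa\ell)+a'\log\ell,\qquad L_*(\tau):=L(\tau,\ell_*,k)
\]
satisfy $\int_0^1L_*\,d\tau=\Psi(k,m)-\mu m$ and, for $|\ell-1|\leq\delta$ and $|\kappa|\leq2\delta$,
\begin{equation}\label{L convex}
L(\tau,\ell,\kappa)\geq L_*+b\,(\kappa-k)+c(\ell-\ell_*)^2+cw(\kappa-k)^2 .
\end{equation}
\end{lemma}

\begin{proof}
The condition $\partial_\ell L(\tau,\ell_*,k)=0$ is a linear differential equation for $a$, which we solve with $a(0)=0$. For $\tilde m$ near $m$,
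\[
\int_0^1L(\tau,\ell_*(\tau;k,\tilde m),k)\,d\tau=\Psi(k,\tilde m)-\mu\tilde m+a(1)\log\ell_*(1;k,\tilde m).
\]
Differentiating at $\tilde m=m$ gives $a(1)=0$, and hence also the value of $\int L_*$. Since $\mu=1+1/p+O(k^2)$, the equation reads $a'=\frac{(p+1)dk}2w'+O(k^2)+O(ka)$. Thus $a=\frac{(p+1)dk}2w+O(wk^2)$, and
\[
b:=\partial_\kappa L(\tau,\ell_*,k)=dn\,wk+d\,a+O(wk^2)=12\gamma wk+O(wk^2).
\]
When $|\ell-1|+|\kappa|=O(\delta)$, we have $L_{\ell\ell}=p+1+O(\delta)$, $L_{\kappa\kappa}=w(dn+O(\delta))$ and $L_{\ell\kappa}=O(w\delta)$. Taylor's formula gives \eqref{L convex} if $\delta$ is small.
\end{proof}

We call $E$ \emph{normalized} if $|E|=P(E)$, which can be arranged by a dilation. We then define $R$ and $\e$ by $P(E)=2s_dR^d$ and $\e=1/R$. Write the radii of $E^*$ as $R_\pm=R(1\pm\e\varsigma)^{1/d}$. The volume constraint is
\[
\frac{(1+\e\varsigma)^{n/d}-(1-\e\varsigma)^{n/d}}{n\e}=2,
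\]
so $\varsigma=d+O(\e^2)$ is a smooth function of $\e$ near $0$. Let $k_\pm=\pm1/R_\pm$. By the implicit function theorem there are $m_\pm$ and $\mu$, smooth in $(\e,p)$, with
\[
R_+^dm_++R_-^dm_-=2R^d,\qquad\partial_m\Psi(k_+,m_+)=\partial_m\Psi(k_-,m_-)=\mu .
\]
Let $\sigma_\pm:=\Psi(k_\pm,m_\pm)-\mu m_\pm$. Since $\Psi$ is even in $k$ and $k_+^2-k_-^2=O(\e^3)$,
\begin{equation}\label{sigma}
m_\pm=1+O(\e^3),\qquad\mu=1+1/p+O(\e^2),\qquad\sigma_+-\sigma_-=O(\e^3).
\end{equation}
The two layers fill $E^*$. They are $U_+=\{R_0\leq|x|\leq R_+\}$ and $U_-=\{R_-\leq|x|\leq R_0\}$ for some $R_0$. Moving $U_+$ outwards and $U_-$ inwards shows that
\begin{equation}\label{Cstar}
\CC(E^*)\leq\CC^*:=s_d\sum_\pm R_\pm^d\,\Psi(k_\pm,m_\pm)=|E|\Big(\frac1p+\gamma\e^2+O(\e^3)\Big).
\end{equation}

We now fix a small $\delta$ for which Lemma \ref{layer} holds and Lemma \ref{density} applies to $|B|\leq\delta$. Extend $J$ by zero to $Z$, so that $0\leq J\leq1$, and let $\fe:=1-Jg(\ell)\geq0$. By Lemma \ref{crossing}(ii),
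\begin{equation}\label{energy}
\CC(E)-\mu|E|=-\int_ZJg_\mu(\ell),\qquad P(E)+\CC(E)-\frac{p+1}p|E|=\int_Z\fe .
\end{equation}
Apply the second identity to normalized sets. By scaling and approximation, we obtain the interpolation inequality of \cite{CG,NTV} with constant one (cf.\ \cite{PR,LPR} for $p=1$):
\begin{equation}\label{interpolation}
P(E)\,\W_p(E)\geq|E|^{1+1/p}.
\end{equation}
Set $\alpha:=|\vartheta-\nu|$ and
\[
G_1:=\mathcal A\cap\{|\ell-1|\leq\delta,\ \alpha\leq\delta\},\qquad G:=G_1\cap\{|B|\leq\delta\},\qquad\mathfrak b:=\one_{Z\setminus G_1}+w|B|\one_{G_1\setminus G}.
\]
Note that $g(\ell)\leq-\ell$ for $\ell\geq3$. Lemmas \ref{crossing} and \ref{density} give
\begin{gather}
\mathfrak b+J\ell\,\one_{Z\setminus G_1}+(\alpha^2+\varphi^2)\one_{G_1}+w|B|^2\one_G\leq C\fe,\label{coercive}\\
w\big(1+|D\vartheta|+|\partial_\tau\varphi|\big)\leq C\mathfrak b\leq C\qquad\text{on }Z\setminus G.\label{bad}
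\end{gather}

The energy does not control the curvature of $\Sigma$. The next lemma lets us use a nearby vector field in place of $\nu$. Let $u$ be Lipschitz on $\Sigma$, and let $\pi$ be a smooth map from a neighborhood of its support to $\RR^d$ or $\Sph^d$. The push-forward by $\pi$ of the current $u[\![\Sigma]\!]$ is represented by the function
\[
u^\sharp(y)=\sum_{z\in\Sigma,\ \pi(z)=y}u(z)\operatorname{sign}\det D\pi(z).
\]
Push-forward commutes with taking the boundary, so $u^\sharp\in BV$ and, with $\|\cdot\|$ the operator norm,
\begin{equation}\label{push}
|Du^\sharp|\leq\pi_\#\big(\|D\pi\|^{d-1}|\nabla u|\,\hd\mres\Sigma\big).
\end{equation}

\begin{lemma}[Calculus with an approximate normal]\label{calculus}
For Lipschitz vector fields $\Theta,Y$ and a Lipschitz function $u$ on $\Sigma$,
\begin{gather}
\int_\Sigma(\Theta\cdot\nu)\Div Y-\nu\cdot DY\,\Theta=\int_\Sigma(Y\cdot\nu)\Div\Theta-\nu\cdot D\Theta\,Y,\label{stokes}\\
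\Big|\int_\Sigma u\,\nu\Big|\leq C\,\hd(\{u\neq0\})^{1/d}\int_\Sigma|\nabla u|.\label{vector}
\end{gather}
If $u\geq0$, then also
\begin{equation}\label{sobolev}
\int_\Sigma u\leq C\,\hd(\{u>0\})^{1/d}\int_\Sigma\big(|\Theta||\nabla u|+u|D\Theta|\big)+\int_\Sigma u|\Theta-\nu|^2 .
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{stokes}, integrate the divergence of the tangent field $(\Theta\cdot\nu)Y-(Y\cdot\nu)\Theta$. The terms containing $D\nu$ cancel because $D\nu$ is symmetric. For \eqref{vector}, let $\pi$ be the projection along the $i$-th axis, so that $\int u^\sharp=\pm\int u\nu_i$. Then use H\"older's inequality, the Sobolev inequality in $BV(\RR^d)$ and \eqref{push}. Finally, apply \eqref{vector} to each $u\Theta_i$ and use $1\leq2\Theta\cdot\nu+|\Theta-\nu|^2$ to get \eqref{sobolev}.
\end{proof}

We refer to \cite{All,Sim} for varifolds and currents, and we write $\mathbf M(V)$ for the total mass. The last preliminary statement is proved in Appendix \ref{app A}.

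\begin{lemma}[Willmore-type inequality]\label{willmore}
Let $d\geq2$. Let $V\neq0$ be an integral $d$-varifold in $\RR^{d+1}$ of finite mass, with first variation $\delta V=-H\|V\|$ and $H\in L^2(\|V\|)$. Then
\[
\int|H|^2\,d\|V\|\geq d^2s_d^{2/d}\,\mathbf M(V)^{1-2/d},
\]
with equality only for round spheres of multiplicity one.
\end{lemma}

\section{Proof of Theorem \ref{thin theorem}}\label{sec thin}

\begin{proof}[Proof of Theorem \ref{thin theorem}]
By Remark \ref{approx} and Reshetnyak's continuity theorem, it is enough to treat smooth sets $E_j$, with the energy of $E_j$ computed using exponents $p_j>1$ such that $p_j\to p$.

\medskip
\noindent\textit{Step one:} We construct an approximate normal on the boundary of a smooth set $E$. Let
\[
\Theta:=6\int_0^1w\,\vartheta\,d\tau,\qquad\bar\fe:=\int_0^1\fe\,d\tau .
\]
Then $|\Theta|\leq1$ and $|D\Theta|\leq C$. We claim that
\begin{equation}\label{Theta}
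1-\Theta\cdot\nu+|D\Theta-D\Theta^T|\leq C\bar\fe,\qquad\mathcal B(D\Theta)^{1/2}\leq\bar\fe^{1/2}+C\bar\fe .
\end{equation}
The bound on $1-\Theta\cdot\nu$ follows from \eqref{coercive}. On $G$, Lemmas \ref{crossing} and \ref{density} give
\[
D\vartheta=P_\theta BP_\theta+O\big(|B|(\alpha+|\varphi|)\big),\qquad\partial_\tau\varphi=-\beta=\tr(P_\theta BP_\theta)+O(|B|^2).
\]
For a large constant $C_1$, put
\[
S:=\frac{P_\theta BP_\theta\,\one_G}{1+C_1|B|+C_1|\varphi|},\qquad\tilde\varphi:=\frac{\varphi\,\one_{G_1}}{1+C_1|\varphi|}.
\]
By \eqref{coercive} and \eqref{bad}, we have $w|D\vartheta-S|+w|\partial_\tau\varphi-\tr S|+|\varphi-\tilde\varphi|\leq C\fe$ on all of $Z$. On $G_1$ we have $\fe\geq(1-\rho)g(\ell)+1-g(\ell)$ and $|B|^2\geq|P_\theta BP_\theta|^2+\beta^2$. So Lemma \ref{density} shows that, if $C_1$ is large,
\[
\tfrac w2\big(|S|^2+(\tr S)^2\big)+\tfrac{p+1}2\tilde\varphi^2\leq\fe\qquad\text{on }Z.
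\]
Let $\bar S=6\int_0^1wS\,d\tau$ and $\bar H=-6\int_0^1w'\tilde\varphi\,d\tau$. Then $\bar S$ is symmetric and $D\Theta=\bar S+O(\bar\fe)$. An integration by parts in $\tau$ gives $\tr\bar S=\bar H+O(\bar\fe)$. Since $\int w=\frac16$ and $\int w'^2=\frac13$, the Cauchy--Schwarz inequality yields
\[
\tfrac1{12}\big(|\bar S|^2+(\tr\bar S)^2\big)+\tfrac{p+1}{24}\bar H^2\leq\bar\fe .
\]
This proves \eqref{Theta}.

\medskip
\noindent\textit{Step two:} We apply this to $E_j/\e_j$ and scale back. On $\Sigma_j=\partial E_j$, set $\Theta_j(z)=\Theta(z/\e_j)$ and $f_j(z)=\e_j^{-2}\bar\fe(z/\e_j)$. By \eqref{energy}, $\int f_j=\mathcal D_{\e_j}(E_j)$. By \eqref{Theta} there is a pointwise scalar multiple $A_j$ of $D\Theta_j$ such that
\begin{equation}\label{macro}
\begin{gathered}
|\Theta_j-\nu|^2\leq C\e_j^2f_j,\qquad|D\Theta_j|^2\leq Cf_j,\qquad\mathcal B(A_j)\leq f_j,\\
|D\Theta_j-A_j|+|D\Theta_j-D\Theta_j^T|\leq C\e_jf_j .
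\end{gathered}
\end{equation}
Moreover, \eqref{coercive} gives $|J\ell-1|\leq C(\fe^{1/2}+\fe)$ on $Z$, and $J\ell\leq C\fe$ where $\ell\geq2$. By Lemma \ref{crossing}(ii), $P(E_j)$ is bounded, and $\e_j^{-1}\int_{E_j}\psi-\int_{\Sigma_j}\psi\to0$ for every $\psi\in C^1_c(\RR^n)$. We pass to a subsequence along which
\[
(z,\nu)_\#(\hd\mres\Sigma_j)\overset*\rightharpoonup\mathbf V,\qquad f_j\,\hd\mres\Sigma_j\overset*\rightharpoonup\boldsymbol\eta .
\]
The measures $(z,\Theta_j)_\#(\hd\mres\Sigma_j)$ also converge to $\mathbf V$.

\medskip
\noindent\textit{Step three:} Here we show that the limit is integral with even multiplicity. Fix $\omega\in\Sph^d$. For $s\in(\frac12,1)$, consider the integer rectifiable currents $[\![\Sigma_j\cap\{\Theta_j\cdot\omega>s\}]\!]$. By the coarea formula and Fatou's lemma, for almost every $s$ their boundaries have bounded mass along a subsequence. For all but countably many $s$, they converge to the current whose normal vector measure is $\int_{\{\nu\cdot\omega>s\}}\nu\,d\mathbf V(\cdot,\nu)$. By the Federer--Fleming closure theorem, this current is integer rectifiable for almost every $s$.

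Choose countably many such caps $K=\{\nu\cdot\omega>s\}$ forming a base for the topology of $\Sph^d$. The mass measure of each limit current dominates $\frac12\mathbf V(\cdot\times K)$. Hence $\mathbf V=(\hd\mres M)\otimes\mathbf V_x$ for a rectifiable set $M$ with unit normal $\nu_M$. For almost every $x\in M$ we have $\int_K\nu\,d\mathbf V_x\in\mathbb Z\,\nu_M(x)$ for all our caps. If $\pm\nu_M(x)\notin K$, this forces $\mathbf V_x(K)=0$. So $\mathbf V_x$ is carried by $\pm\nu_M(x)$ and has integer weights. The two weights are equal, because $|E_j|\to0$ implies $[\![\Sigma_j]\!]\to0$. The common weight defines the integral varifold $V$.

\medskip
\noindent\textit{Step four:} Along a further subsequence, $(z,\Theta_j)_\#(A_j\hd\mres\Sigma_j)\overset*\rightharpoonup A\mathbf V$. By \eqref{macro}, $A$ is symmetric and $A\nu=0$. By the convexity of $\mathcal B$ (see \cite[Section 4]{Hut}),
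\begin{equation}\label{local lsc}
\int\mathcal B(A)\,d\mathbf V\leq\boldsymbol\eta(\RR^n).
\end{equation}
Use \eqref{stokes} with $\Theta_j$ and $Y=\psi(z,\Theta_j)\,\omega$, where $\psi\in C_c^1(\RR^n\times\RR^n)$ and $\omega$ is a constant vector. Since $|\nu^TD\Theta_j|\leq|D\Theta_j-D\Theta_j^T|$, the bounds \eqref{macro} allow us to pass to the limit, and
\[
\int\big(P_\nu\nabla_x\psi+A\nabla_\nu\psi-\psi\,(\tr A)\,\nu\big)\,d\mathbf V=0 .
\]
The measure $\mathbf V$ is invariant under $\nu\mapsto-\nu$. Hence this identity and \eqref{local lsc} remain true when $A$ is replaced by its odd part in $\nu$. For $\psi$ depending only on $x$ and $P_\nu$, the identity then states that $V$ is a curvature varifold with second fundamental form $A$ and mean curvature $H=-(\tr A)\nu$. The theorem follows from \eqref{local lsc}.
\end{proof}

\section{Proof of Theorems \ref{shell theorem} and \ref{main}}

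\begin{proof}[Proof of Theorem \ref{shell theorem}]
The main task is to find $R_1,c_1>0$ with the following property. If $p\in(1,\bar p]$ and $E$ is a smooth normalized set with $R\geq R_1$, then there are points $x_\pm$ with $|x_+-x_-|\leq R$ and
\begin{equation}\label{goal}
\CC(E)-\CC^*\geq\frac{c_1}{R^4}\int_E\min\Big\{1,\dist^2\big(x,(U_++x_+)\cup(U_-+x_-)\big)\Big\}\,dx .
\end{equation}
Suppose not, and let $(E_j,p_j)$ be a counterexample for $R_1=j$ and $c_1=1/j$. We may assume that $p_j$ converges. We mostly omit the index $j$, and $o(\cdot)$ refers to $j\to\infty$. The failure of \eqref{goal} gives $\CC(E)\leq\CC^*+\e^4|E|$. So by \eqref{Cstar},
\begin{equation}\label{upper}
P(\e E)=2s_d,\qquad|\e E|=2s_d\e,\qquad\mathcal D_\e(\e E)\leq2\gamma s_d+o(1).
\end{equation}

\medskip
\noindent\textit{Step one:} We show that, after translations and along a subsequence,
\begin{equation}\label{double sphere}
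(z,\nu)_\#\big(\hd\mres\partial(\e E)\big)\overset*\rightharpoonup(\hd\mres\Sph^d)(dx)\otimes(\delta_x+\delta_{-x}).
\end{equation}
Both sides have mass $2s_d$, so no area escapes to infinity. We use the notation of Section \ref{sec thin} for the sets $\e_jE_j$. Note that $\mathcal B(A)\geq\gamma(\tr A/d)^2$ whenever $A\nu=0$.

Let $d\geq2$. For a unit lattice cube $K$, apply \eqref{sobolev} to a cutoff function between $K$ and the concentric cube $3K$. Sum over the cubes with $\hd(\Sigma_j\cap3K)\leq\eta$. By \eqref{macro}, together they carry area at most $C\eta^{1/d}+o(1)$. There are at most $C/\eta$ other cubes. Order the cubes by decreasing area, and group those that stay at bounded distance along a subsequence, as in \cite{NTV,CG}. This gives at most countably many mutually diverging sequences $x_j^i$ such that the limits $2V^i\neq0$ of $\Sigma_j-x_j^i$ satisfy $\sum_i\mathbf M(V^i)=s_d$. By \eqref{local lsc} and \eqref{upper}, $\sum_i\int|H|^2d\|V^i\|\leq d^2s_d$. Lemma \ref{willmore} now gives
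\[
\sum_i\big(\mathbf M(V^i)/s_d\big)^{1-2/d}\leq1=\sum_i\mathbf M(V^i)/s_d .
\]
So there is only one $V^i$, and it is a unit sphere. This proves \eqref{double sphere}.

Let $d=1$, and apply \eqref{sobolev} to the indicator function of a component of $\Sigma_j$. For a small constant $c$, the components on which $\int|D\Theta_j|\leq c$ have total length $o(1)$. By \eqref{macro}, the others have length bounded below, so their number is bounded. After separate translations, their arclength parametrizations converge to closed unit speed $W^{2,2}$ curves, and $\tr A_j$ converges weakly to the curvature $H$. These curves have total length $4\pi$, and $\int H^2\leq4\pi$. Hence $\int|H|\leq4\pi$, with equality only if $|H|=1$ almost everywhere. By Fenchel's theorem there are at most two curves, and if there are two, both are unit circles. Since $[\![\Sigma_j]\!]\to0$ after any translations, the circles must then coincide with opposite orientations, which is \eqref{double sphere}.

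Suppose that there is a single curve. Its current vanishes, so it passes at least twice through each of its points. Every linear function therefore takes its extreme values on the curve at four or more parameters. By the area formula, the part of the curve on the boundary of its convex hull already has $\int|H|\geq4\pi$. Thus $|H|=1$, and the whole curve lies on this boundary. It is then a covering of the boundary and has nonzero current, a contradiction.

\medskip
\noindent\textit{Step two:} Here we apply the calibration, working at first with the unscaled set $E$. Let $\Sigma_+=\Sigma\cap\{z\cdot\nu>0\}$ and $\Sigma_-=\Sigma\setminus\Sigma_+$. On $\Sigma_\pm\times(0,1)$, let $k,\ell_*,a,b,L,L_*$ be the objects of Lemma \ref{layer} for $(k_\pm,m_\pm)$. Define
\begin{align*}
\mathfrak f&:=-Jg_\mu(\ell)+\partial_\tau(a\varphi)-L_*-b\,\big(\tfrac1d\Div\vartheta-k\big),\\
\mathfrak q&:=\mathfrak b+J\ell\,\one_{Z\setminus G_1}+\big(\alpha^2+(\ell-\ell_*)^2\big)\one_{G_1}+w|D\vartheta-kP_\nu|^2\one_G .
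\end{align*}
By \eqref{coercive}, $\mathfrak q\leq C(\fe+\e^2)$. We claim that $\mathfrak f\geq c\,\mathfrak q$ when $\e$ is small.

On $G$ we have $D\vartheta=\kappa P_\theta P_\nu+\ell^{-1}P_\theta NQP_\nu$. Since $\tr(P_\theta P_\nu)=d+O(\alpha^2)$ and $\tr(P_\theta NQP_\theta)=0$,
\[
\Div\vartheta=d\kappa+O(\alpha^2+\alpha|N|),\qquad|D\vartheta-kP_\nu|\leq C(|\kappa-k|+\alpha+|N|).
\]
As $J=\rho(1-\alpha^2/2)$, Lemma \ref{density} gives
\[
\mathfrak f\geq L(\tau,\ell,\kappa)-L_*-b(\kappa-k)+(c-C\e)(\alpha^2+w|N|^2),
\]
and we conclude by \eqref{L convex}. On $G_1\setminus G$ we have $1-J\geq c(\alpha^2+\mathfrak b)$. By \eqref{bad},
\[
\mathfrak f\geq L(\tau,\ell,0)-L_*+bk+c(\alpha^2+\mathfrak b)-C\e\mathfrak b,
\]
and we conclude by \eqref{L convex} with $\kappa=0$. On $Z\setminus G_1$ we use $L_*=-1+O(\e)$ and \eqref{coercive} to get $\mathfrak f\geq\fe-C\e(1+J\ell)\geq c(1+J\ell)$. The claim is proved.

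Write $b_\pm$ for the function $b$ on $\Sigma_\pm$, and put
\[
\bar b_\pm:=\int_0^1b_\pm\,d\tau=2\gamma k_\pm(1+O(\e)),\qquad\Theta_\pm:=\int_0^1\frac{b_\pm}{\bar b_\pm}\,\vartheta\,d\tau,\qquad q:=R^2\int_0^1\mathfrak q\,d\tau .
\]
The weights $b_\pm/\bar b_\pm$ are probability densities bounded by $Cw$.

\emph{From here to the end of Step six we rescale space by $\e$}, keeping the names $E,\Sigma,\Theta_\pm,q$. Thus the radii of the shell are $r_\pm=\e R_\pm\to1$, and $k=k_\pm=\pm1/r_\pm$ on $\Sigma_\pm$. Each of the two fields $\Theta=\Theta_\pm$ satisfies, on all of $\Sigma$,
\begin{equation}\label{q bounds}
|\Theta-\nu|^2\leq2(1-\Theta\cdot\nu)\leq C\e^2q,\qquad|D\Theta-kP_\nu|^2\leq Cq,\qquad|\nu^TD\Theta|\leq C\e(q+q^{1/2}).
\end{equation}
Here we used \eqref{bad} off $G$, and the identity $\nu^TD\vartheta=(\nu-\theta)^TD\vartheta$ on $G$. Let
\[
\EE:=\int_\Sigma q\leq C,\qquad X_\pm:=\frac{\Div\Theta_\pm}{k_\pm}-d,\qquad\Delta_\pm:=\hd(\Sigma_\pm)-s_dr_\pm^d .
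\]
Then $\int_{\Sigma_\pm}X_\pm^2\leq C\EE$. Also $\Delta_++\Delta_-=0$, because $E$ and $E^*$ have the same perimeter. Now integrate $\mathfrak f\geq c\,\mathfrak q$. The term $\partial_\tau(a\varphi)$ drops out, since $a(0)=a(1)=0$. Let $\mathcal R$ denote $R^{2-d}$ times the left side of \eqref{goal}. By \eqref{energy}, \eqref{Cstar}, \eqref{sigma} and $\int_0^1L_*=\sigma_\pm$,
\begin{equation}\label{calibrated}
\mathcal R\geq c\,\EE-C\e|\Delta_+|+\sum_\pm\Big(\frac{2\gamma}d+O(\e)\Big)\int_{\Sigma_\pm}X_\pm .
\end{equation}

\medskip
\noindent\textit{Step three:} In this step we show that the part of $\Sigma$ that is not close to the sphere is negligible. Let $\mathcal N_\pm=\{(x,\pm x)\colon x\in\Sph^d\}$. Fix Lipschitz cutoff functions $\Phi_\pm$ that equal $1$ within distance $\frac18$ of $\mathcal N_\pm$ and vanish beyond distance $\frac14$. Put $\chi_\pm=\Phi_\pm(z,\Theta_+)$.

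Each sheet gets its own center. Let $y_\pm$ minimize $\int\chi_\pm(|z-y|-r_\pm)^2$ over $|y|\leq\frac14$, and define
\[
h_\pm:=\frac{|z-y_\pm|}{r_\pm}-1,\qquad e_\pm:=\pm\frac{z-y_\pm}{|z-y_\pm|},\qquad t_\pm:=|\nu-e_\pm|,
\]
\[
\TT:=\sum_\pm\int_{\Sigma_\pm}\big(t_\pm^2+\min\{1,h_\pm^2\}\big),\qquad\QQ:=\EE+\TT\leq C .
\]
By \eqref{double sphere}, $y_\pm\to0$ and $\TT\to0$. In particular $y_\pm$ is an interior minimum, so
\begin{equation}\label{center}
\int_\Sigma\chi_\pm h_\pm e_\pm=0 .
\end{equation}

Fix a small $\eta>0$. Let $u=\Phi(z,\Theta_+)$, where the Lipschitz cutoff $\Phi$ vanishes within distance $\eta$ of $\mathcal N_+\cup\mathcal N_-$ and equals $1$ beyond distance $2\eta$. By Chebyshev's inequality, for large $j$,
\[
\hd(\{u>0\})\leq C_\eta(\TT+\e^2\EE).
\]
This is both $o(1)$ and at most $C_\eta\QQ$. Since $|D\Theta_+|\leq C(1+q^{1/2})$, inequality \eqref{sobolev} gives
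\[
\int_\Sigma u\leq C_\eta\,\hd(\{u>0\})^{1/d}\int_{\{u>0\}}(1+q)+C\e^2\EE=o(\QQ).
\]
Also $\hd(\{|\Theta_+-\nu|>\eta\})=o(\QQ)$. At points of $\Sigma_\pm$ where $u<1$ and $|\Theta_+-\nu|\leq\eta$, we have $t_\pm+|h_\pm|\leq C\eta$. Letting $\eta\to0$ slowly with $j$, we obtain sets $\Sigma'_\pm\subset\Sigma_\pm$ such that
\[
t_\pm+|h_\pm|=o(1)\text{ uniformly},\qquad\chi_\pm=1,\qquad\chi_\mp=0\qquad\text{on }\Sigma_\pm',
\]
and such that $\Sigma'':=\Sigma\setminus(\Sigma'_+\cup\Sigma'_-)$ has area $o(\QQ)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{negligible}
\int_{\Sigma''}\big(1+|D\Theta_\pm|\big)=o(\QQ),\qquad\int_\Sigma|\nabla\chi_\pm|=o(\QQ).
\end{equation}
In what follows, terms of third order in $h_\pm$ and $t_\pm$ have integral $o(\QQ)$ over $\Sigma'_\pm$. We drop the subscript $\pm$ when only one sheet is involved.

\medskip
\noindent\textit{Step four:} Next we prove that each sheet covers the sphere once, and we use the volume constraint. Let $\pi(z)=(z-y)/|z-y|$, and orient $\Sph^d$ so that $\pi$ preserves orientation on $\Sigma'$. Its Jacobian there is
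\[
\frac{1-t^2/2}{r^d(1+h)^d}=1+o(1).
\]
Let $\mathsf n(\omega)$ be the number of points in $\Sigma'\cap\pi^{-1}(\omega)$. By \eqref{negligible}, $\|\mathsf n-\chi^\sharp\|_{L^1}=o(\QQ)$. By \eqref{push}, \eqref{negligible} and the Poincar\'e inequality, $\chi^\sharp$ is within $o(\QQ)$ in $L^1$ of its mean. This mean tends to $1$ by \eqref{double sphere}. Since $\mathsf n$ is integer valued, it follows that
\begin{equation}\label{degree}
\|\mathsf n-1\|_{L^1(\Sph^d)}=o(\QQ).
\end{equation}
We compute $\int\mathsf n$ by the area formula and expand the Jacobian, which gives
\begin{equation}\label{area}
\Delta=\int_{\Sigma'}\Big(d\,h-\frac{dn}2h^2+\frac{t^2}2\Big)+o(\QQ).
\end{equation}

Apply the divergence theorem to a field supported in $B(0,3)$ that equals $z$ on $B(0,2)$. The relative isoperimetric inequality outside a ball gives $|E\setminus B(0,2)|\leq C\hd(\Sigma'')^{n/d}=o(\QQ)$. On $\Sigma'_\pm$ we have $z\cdot\nu=y_\pm\cdot\nu\pm r_\pm(1+h)(1-t^2/2)$, and $\int_{\Sigma'_\pm}\nu=o(\QQ)$ by \eqref{vector} with $u=\chi_\pm$. Using \eqref{area}, we find
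\[
n|E|=\sum_\pm\pm r_\pm\Big(s_dr_\pm^d+\Delta_\pm+\frac{\Delta_\pm}d\Big)+O(\QQ).
\]
But $n|E|=s_d(r_+^n-r_-^n)$ and $\Delta_-=-\Delta_+$. Hence
\begin{equation}\label{Delta}
\Delta_\pm=O(\QQ),\qquad\int_{\Sigma'_\pm}h_\pm=O(\QQ).
\end{equation}

\medskip
\noindent\textit{Step five:} We establish on each sheet the Poincar\'e inequality
\begin{equation}\label{poincare}
\int_{\Sigma'}h^2\leq\frac1{2n}\int_{\Sigma'}t^2+o(\QQ).
\end{equation}
Let $f$ be the truncation of $(\chi h)^\sharp$ to $[-1,1]$, and let
\[
\mathcal O=\{\mathsf n=1\}\setminus\pi(\Sigma''\cap\{\chi>0\}).
\]
By \eqref{negligible} and \eqref{degree}, both $\Sph^d\setminus\mathcal O$ and $\Sigma'\setminus\pi^{-1}(\mathcal O)$ have area $o(\QQ)$. On $\Sigma'\cap\pi^{-1}(\mathcal O)$ the map $\pi$ is injective and $f\circ\pi=h$. Thus $\|f\|_2^2=\int_{\Sigma'}h^2+o(\QQ)$.

Let $f_1$ be the projection of $f$ onto the spherical harmonics of degree at most one. The integral $\int_{\Sigma'}h$ is both $O(\QQ)$ and $o(1)$, so it is $o(\QQ^{1/2})$. Together with \eqref{center}, this gives $\|f_1\|_2^2=o(\QQ)$. Solve $-\Delta_{\Sph^d}\psi=f-f_1$. Since $f$ is bounded, $\psi\in C^1$ and $|\nabla\psi|\leq C$. The eigenvalue of degree two is $2n$, so $\|\nabla\psi\|_2^2\leq\|f\|_2^2/(2n)$. Using \eqref{push}, \eqref{negligible} and $|\nabla h|\leq t/r$, we get
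\[
\|f\|_2^2-\|f_1\|_2^2=\int\nabla\psi\cdot dDf\leq\frac{1+o(1)}{\sqrt{2n}}\,\|f\|_2\Big(\int_{\Sigma'}t^2\Big)^{1/2}+o(\QQ).
\]
Young's inequality gives \eqref{poincare}.

\medskip
\noindent\textit{Step six:} We now estimate the last term in \eqref{calibrated}. On $\Sigma'$,
\[
\nabla h=kP_\nu e,\qquad De=\frac k{1+h}P_eP_\nu,\qquad\Div e=k\,\frac{d-|P_\nu e|^2}{1+h},\qquad|P_\nu e|^2=t^2-\frac{t^4}4 .
\]
Use \eqref{stokes} with $Y=\chi e$ and with $Y=\chi he$. By \eqref{negligible}, only $\Sigma'$ matters. There $|\nu\cdot DY\Theta|\leq Ct|\Theta-\nu|$ and $|\nu\cdot D\Theta\,Y|\leq Ct|\nu^TD\Theta|$. By \eqref{q bounds}, these two terms and $(1-\Theta\cdot\nu)\Div Y$ have integrals $O(\e\QQ)$. Therefore
\[
\int_{\Sigma'}\Div Y=k\int_{\Sigma'}(X+d)\,Y\cdot\nu+o(\QQ).
\]
We have $e\cdot\nu=1-t^2/2$ and $\int_{\Sigma'}|X|t^2=o(\QQ)$. So the two choices of $Y$ give
\begin{align}
\int_{\Sigma'}X&=\int_{\Sigma'}\Big(-d\,h+d\,h^2+\frac{d-2}2t^2\Big)+o(\QQ),\label{first}\\
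\int_{\Sigma'}Xh&=\int_{\Sigma'}(t^2-d\,h^2)+o(\QQ).\label{second}
\end{align}
By \eqref{poincare}, $\int_{\Sigma'}(t^2-d\,h^2)\geq c\int_{\Sigma'}(t^2+h^2)-o(\QQ)$. Summing \eqref{second} over the two sheets yields $c\,\TT\leq C(\EE\TT)^{1/2}+o(\QQ)$, and so $\QQ\leq C\EE$. Adding \eqref{area} to \eqref{first} yields
\[
\int_{\Sigma_\pm}X_\pm+\Delta_\pm=\frac{d-1}2\int_{\Sigma_\pm'}(t^2-d\,h^2)+o(\QQ)\geq-o(\QQ).
\]
We insert this in \eqref{calibrated}, and use $\Delta_++\Delta_-=0$ and \eqref{Delta}. For large $j$,
\begin{equation}\label{final}
\mathcal R\geq c\,\EE-o(\QQ)\geq c\,\QQ .
\end{equation}

\medskip
\noindent\textit{Step seven:} We return to the original scale and conclude. Let $x_\pm=Ry_\pm$. For $(z,\tau)\in G_1$ with $z\in\Sigma_\pm$, the point $x_\pm+(\pm R_\pm-\tau\ell_*)e_\pm$ lies in $U_\pm+x_\pm$. Its distance from $z-\tau v$ is at most $C(R|h|+t+\alpha+|\ell-\ell_*|)$. Off $G_1$ we have $J\ell\leq\mathfrak q$. By Lemma \ref{crossing}(ii), the integral in \eqref{goal} is at most $CR^{d+2}\QQ$. So \eqref{final} gives \eqref{goal} for large $j$, with a constant independent of $j$. This contradiction proves \eqref{goal}.

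Now let $1\leq p<\bar p$, and let $E$ be any normalized set with $R>R_1$. By scaling, this condition is a lower bound on $P(E)/|E|^{d/n}$. Apply \eqref{goal} to the approximations of Remark \ref{approx}, after normalizing them. Since $\CC^*$ and $U_\pm$ depend continuously on $(R,p)$, we obtain $\CC(E)\geq\CC^*$. This applies to $E^*$ as well, so $\CC(E^*)=\CC^*$ by \eqref{Cstar}. The inequality is proved.

If equality holds, the integrals in \eqref{goal} tend to zero along the approximations. The points $x_\pm$ then stay bounded, and in the limit $E\subset(U_++x_+)\cup(U_-+x_-)$ up to a null set. Since $|U_+|+|U_-|=|E|$, the set $E$ equals this union, and the two pieces overlap in a null set. If $x_+\neq x_-$, the spheres $\partial B(x_\pm,R_0)$ cross transversally, because $|x_+-x_-|\leq R<2R_0$. Near a crossing point the two pieces share an open set, which is impossible. So $x_+=x_-$, and $E$ is a translate of $E^*$.
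\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\omega(P)$ be the value of $\W_p$ at the shell of volume $1$ and perimeter $P$. By scaling, \eqref{Cstar} and $\CC(E^*)=\CC^*$, for large $P$ we have
\[
\omega(P)=P^{-1}\,\Upsilon\big((2s_d)^{1/d}P^{-n/d}\big),\qquad\Upsilon(\e)=1+\gamma\e^2+O(\e^3),
\]
where $\Upsilon$ is smooth near $0$. Hence $\omega''(P)=(2+o(1))P^{-3}$. After increasing $I_0$, the function $P+\lambda\omega(P)$ is strictly convex on $[I_0,\infty)$. It has a unique minimum point $P_\lambda=(1+o(1))\sqrt\lambda$, and its minimum has the stated expansion.

By \eqref{interpolation}, sets of unit volume with $P(E)<I_0$ have energy at least $\lambda/I_0$, which exceeds this minimum when $\lambda$ is large. By Theorem \ref{shell theorem}, the minimizing sets $E$ are therefore exactly the shells of volume $1$ and perimeter $P_\lambda$. Their thickness is $(2+o(1))/P_\lambda$. The radial transport used in \eqref{Cstar} is optimal, so by Theorem \ref{known}(i) its target is the only possible $F$.
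\end{proof}

\begin{remark}[Other powers]
The same deduction applies to the energies $P+\lambda\W_p^{s}$ of \cite{CG} for every $s>0$, since $\omega^s$ is also strictly convex for large $P$.
\end{remark}

\appendix
\section{Proof of Lemma \ref{willmore}}\label{app A}

The case $d=2$ is classical. For $d\geq3$, the second variation argument is that of \cite{FL,CM}. We apply it to minimizing sequences, so that no extremal function on the varifold is needed.

\begin{proof}[Proof of Lemma \ref{willmore}]
Integrals are taken with respect to $\|V\|$ unless indicated otherwise, and gradients are tangential. By \cite[Chapter 5]{Bra}, $H$ is normal to $V$ almost everywhere. In the equality case it suffices to show that $V$ is carried by a round sphere. Indeed, $V$ is then stationary in that sphere, its multiplicity is constant by the constancy theorem, and equality forces the constant to be one.

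If $d=2$, the monotonicity identity \cite[Appendix]{KS} gives, for almost every $x_0$,
\[
\frac1{16}\int|H|^2\geq\pi+\int\Big|\frac{H(x)}4+\frac{(x-x_0)^\perp}{|x-x_0|^2}\Big|^2 .
\]
This proves the inequality. If equality holds, Fubini's theorem provides a point $x$ with $H(x)\neq0$ such that $|x-x_0|^2H(x)=-4(x-x_0)^\perp$ for almost every $x_0$. This is the equation of a sphere.

Let $d\geq3$ and $q=2d/(d-2)$. For $u\in C^1(\RR^n)$ bounded with bounded gradient, set
\[
\mathcal I(u):=\int|\nabla u|^2+\frac{d-2}{4d}|H|^2u^2,\qquad\Lambda:=\inf\{\mathcal I(u)\colon\|u\|_q=1\}.
\]
Compactly supported functions give the same infimum. Write $\Lambda=\frac{d(d-2)}4\Lambda_0$. We show that $\Lambda_0\geq s_d^{2/d}$; the inequality of the lemma is then the case of constant $u$.

For $x_0\in\RR^n$ and $s>0$, let $\xi\colon\RR^n\to\Sph^n$ be the inverse stereographic projection of $(x-x_0)/s$. Its conformal factor is $\Omega=2s/(s^2+|x-x_0|^2)$. The Euclidean gradient $X$ of $\log\Omega$ has derivative $X\otimes X-\frac12(\Omega^2+|X|^2)I$. Expanding the squares and using the first variation along $u^2X$, we obtain
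\begin{equation}\label{conformal}
\mathcal I(u)-\frac{d(d-2)}4\int\Omega^2u^2=\int\Big|\nabla u-\frac{d-2}2uX^\top\Big|^2+\frac{d-2}{4d}\,|H-d\,X^\perp|^2u^2 .
\end{equation}
Let $\|u\|_q=1$. By Hersch's lemma \cite{LY}, we can choose $x_0$ and $s$ so that $\int|u|^q\xi=0$. Then, uniformly in $u$,
\[
\|u(1\pm\eta\xi_i)\|_q^2=1+(q-1)\eta^2\int|u|^q\xi_i^2+O(\eta^3).
\]
Test the definition of $\Lambda$ with these functions, and sum over both signs and all $i$. Since $\sum_i\mathcal I(u\xi_i)=\mathcal I(u)+d\int\Omega^2u^2$,
\begin{equation}\label{second variation}
\mathcal I(u)+d\int\Omega^2u^2\geq(q-1-C\eta)\Lambda-(n+1)\eta^{-2}\big(\mathcal I(u)-\Lambda\big).
\end{equation}
Take a compactly supported minimizing sequence. As $q-2=4/(d-2)$, it follows from \eqref{conformal} and \eqref{second variation} that $\int\Omega^2u^2\to\Lambda_0$ and that the right side of \eqref{conformal} tends to zero.

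Let $\tilde V=\xi_\#V$ and $\tilde u=(u\,\Omega^{1-d/2})\circ\xi^{-1}$. On the support of $\tilde u$, the mean curvature $\tilde H$ of $\tilde V$ in $\Sph^n$ has length $\Omega^{-1}|H-d\,X^\perp|$. Thus, with norms taken with respect to $\|\tilde V\|$,
\[
\|\tilde u\|_q=1,\qquad\|\tilde u\|_2^2\to\Lambda_0,\qquad\|\nabla\tilde u\|_2+\|\tilde H\tilde u\|_2\to0 .
\]

We need the following fact. For each $\sigma<s_d$, all integral $d$-varifolds $V'$ in $\Sph^n$ with $\mathbf M(V')\leq\sigma$ satisfy
\begin{equation}\label{gap}
\mathbf M(V')^{1-1/d}\leq C_\sigma\|\delta_{\Sph^n}V'\|(\Sph^n).
\end{equation}
For small masses this follows from Allard's isoperimetric inequality in $\RR^{n+1}$ \cite[7.1]{All}. If \eqref{gap} failed, his compactness theorem \cite[6.4]{All} would therefore produce a nonzero stationary integral varifold in $\Sph^n$ of mass less than $s_d$. The cone over it would be stationary with density less than one at the vertex, contradicting the upper semicontinuity of the density.

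Fix $l>0$ with $l^2>\Lambda_0/s_d$. By Chebyshev's inequality, $\|\tilde V\|(\{|\tilde u|>l\})\leq\sigma<s_d$ eventually. Apply \eqref{gap} to the restrictions of $\tilde V$ to the superlevel sets of $f=(|\tilde u|-l)_+^{2(d-1)/(d-2)}$, and integrate over the levels using \cite[4.10]{All}. This gives $\|f\|_{d/(d-1)}\leq C_\sigma(\|\nabla f\|_1+\|\tilde Hf\|_1)$. By the Cauchy--Schwarz inequality,
\[
\|(|\tilde u|-l)_+\|_q\leq C_\sigma\big(\|\nabla\tilde u\|_2+\|\tilde H\tilde u\|_2\big)\to0 .
\]
Hence $1=\lim\|\min\{|\tilde u|,l\}\|_q^q\leq l^{q-2}\Lambda_0$. Letting $l^2\downarrow\Lambda_0/s_d$ gives $\Lambda_0\geq s_d^{2/d}$.

In the equality case, a constant $u$ attains $\Lambda$. By \eqref{second variation}, the right side of \eqref{conformal} vanishes. So $x-x_0$ is normal to $V$ and $H=d\,X$ almost everywhere. The first variation along $\psi(|x-x_0|)(x-x_0)$ now reads
\[
\int\psi(|x-x_0|)\,\frac{s^2-|x-x_0|^2}{s^2+|x-x_0|^2}=0
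\]
for all test functions $\psi$. Therefore $V$ is carried by $\partial B(x_0,s)$.
\end{proof}

\section{Proof of Proposition \ref{breaking}}\label{app B}

\begin{proof}[Proof of Proposition \ref{breaking}]
By scaling, we may minimize $\mathcal F(E):=(P(E)+\W_1(E))/(2\pi)-5$ among sets of area $5\pi$. Consider a rectangle of width $2$ capped by two unit half discs. Move each half of the rectangle sideways by $1$, and move the caps radially. This gives $\mathcal F\leq(2\sqrt2-2)/3<0.28$. We show that every radial set $E$ has $\mathcal F(E)>0.28$.

If $P(E)\geq7\pi$, then \eqref{interpolation} gives $\mathcal F(E)\geq2/7>0.28$. Otherwise, let $r_1\geq r_2\geq r_3$ be the three largest radii of the boundary circles, with missing radii set to zero. Then $r_1+r_2+r_3<7/2$ and $r_1\geq\sqrt5$, so $r_3<0.64$. Let $r=(5+r_2^2)^{1/2}$. We have $0\leq r^2-r_1^2\leq r_3^2$, and hence
\[
r\leq r_1+r_3^2/4\leq r_1+r_3-r_3^2 .
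\]
Thus $r+r_2<7/2$ and $r-r_2>10/7$, which gives $r_2<29/28<\sqrt5/2$.

The function $u(x)=\min\{\sqrt{10}-|x|,\sqrt{10}-2\sqrt2\,r_2+|x|\}_+$ is nonnegative and $1$-Lipschitz. So $\W_1(E)\geq2\int_Eu-\int_{\RR^2}u$. For the annulus $\tilde E=\{r_2<|x|<r\}$, direct integration gives
\[
2\int_{\tilde E}u-\int_{\RR^2}u=\frac{2\pi}3\Big(10^{3/2}-2r^3+(4\sqrt2-2)r_2^3\Big).
\]
The set $\tilde E\setminus E$ has area at most $\pi r_3^2$, and $u\leq1$ on it. Therefore, with $f(s)=s^{1/2}-\frac23s^{3/2}$,
\[
\mathcal F(E)\geq\frac{10^{3/2}}3-5+f(5+r_2^2)+r_2+1.2\,r_2^3 .
\]
The function $f$ is concave, and its chord over $[5,25/4]$ has slope greater than $-2.16$. Also $10^{3/2}/3-5+f(5)>0.32$. Hence
\[
\mathcal F(E)>0.32+r_2\big(1-2.16\,r_2+1.2\,r_2^2\big)\geq0.32,
\]
since the quadratic factor has negative discriminant.
\end{proof}

\end{document}
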